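# The Bartnik mass of almost minimal spheres, and a counterexample to Bartnik's extension conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the outer-minimizing Bartnik mass of $(S^2,g,H)$ for every non-round metric $g$ and every sufficiently small positive function $H$. It equals $\sqrt{|S^2|_g/16\pi}$ if $-\Delta_g+K_g\ge0$, and it is infinite otherwise. In the second case every extension contains a horizon, which disproves Bartnik's extension conjecture. We also show that the no-horizon and outer-minimizing definitions of the Bartnik mass differ on an open set of data. The main tool is a quantitative strong maximum principle whose only ambient curvature hypothesis is $R\ge0$.

## 1. Introduction

Let $\mathbb B\subset\mathbb R^3$ be the open unit ball, $M=\mathbb R^3\setminus\mathbb B$ and $\Sigma=\partial M$. For a smooth metric $g$ on $\Sigma$, write $|\Sigma|_g=4\pi r^2$, and let $\lambda_1(g)$ be the first eigenvalue of $L=L_g=-\Delta_g+K_g$.

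An *extension* of $(g,H)$ is a smooth asymptotically flat metric $\gamma$ on $M$, with scalar curvature $R\ge0$, that induces the metric $g$ and mean curvature $H$ on $\Sigma$. Mean curvatures refer to the normal pointing to infinity. Asymptotic flatness means $\gamma_{ij}-\delta_{ij}=O_2(|x|^{-p})$ and $R=O(|x|^{-q})$, with $p>1/2$ and $q>3$. As in [AJ], the topology of $M$ is fixed. We write $m$ for the ADM mass.

An *enclosing surface* is the boundary of a bounded open set containing $\mathbb B$; it may touch $\Sigma$. We call $\Sigma$ *outer-minimizing* if no enclosing surface has smaller area, and *strictly* outer-minimizing if all others have larger area. The two standard versions of Bartnik's mass [Ba, Br] are

$$\mathfrak m_{\rm out}(g,H)=\inf\{m:\ \Sigma\text{ is outer-minimizing}\},$$
$$\mathfrak m_{\rm nh}(g,H)=\inf\{m:\ M\setminus\Sigma\text{ contains no closed minimal surface}\}.$$

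The infima are over extensions of $(g,H)$, and $\inf\emptyset=+\infty$.

### Previous results

Huisken and Ilmanen [HI] proved that $\mathfrak m_{\rm out}$ is at least the Hawking mass. Mantoulidis and Schoen [MS] showed that the Bartnik mass is $r/2$ when $H=0$ and $\lambda_1>0$.

For $H>0$, Cabrera Pacheco, Cederbaum, McCormick and Miao [CCMM] obtained an upper bound that becomes sharp as $H\to0$. Further bounds appear in [MWX, CM, MP]. Chau and Han [CH, Theorem 1.1] proved that if $\lambda_1\ge0$ and $H>0$, then every $m>r/2$ is the mass of an extension foliated by strictly mean convex spheres, starting at $\Sigma$. For such data, therefore,

$$\frac r2\Big(1-\frac1{16\pi}\int_\Sigma H^2\Big)\le \mathfrak m_{\rm out}(g,H)\le\frac r2. \tag{1}$$

To my knowledge, no exact value was known on any open set of data.

Anderson and Jauregui [AJ] list three conjectures of Bartnik. They disproved the mass-minimization conjecture. Anderson [An] disproved the static extension conjecture, although local versions hold [AH]. The remaining one is the *extension conjecture*, stated as open in [AJ, Conjecture I]. It asserts that every ball with $R\ge0$ and strictly mean convex boundary has an extension with no enclosing minimal surface. Here the extension may have smaller boundary mean curvature than the ball.

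The two versions of the mass are compared in [Ja]. I know of no earlier example with $H>0$ in which they differ.

### New results

**Theorem A.** *Let $g$ be non-round. There is $\epsilon(g)>0$, locally uniform in the $C^\infty$ topology, such that every extension with $H\le\epsilon(g)$ and outer-minimizing boundary has $m\ge r/2$. The inequality is strict if $\Sigma$ is strictly outer-minimizing. Consequently,*

$$\mathfrak m_{\rm out}(g,H)=\sqrt{\frac{|\Sigma|_g}{16\pi}}\qquad\text{if }\lambda_1(g)\ge0\text{ and }0<H\le\epsilon(g).$$

*The infimum over strictly outer-minimizing extensions has the same value and is not attained.*

So the Penrose inequality holds with no error term for non-round boundaries of small mean curvature. This fails for round $g$ and small constant $H>0$, where the lower bound in (1) is attained.

**Theorem B.** *If $\lambda_1(g)<0$, there is $\epsilon(g)>0$ such that every extension with $H\le\epsilon(g)$ contains an enclosing minimal surface in its interior, of area less than $|\Sigma|_g$. Hence $\mathfrak m_{\rm out}=\mathfrak m_{\rm nh}=+\infty$.*

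*Such data occur on the boundary of a ball with positive scalar curvature, strictly mean convex boundary and no closed minimal surfaces. Thus the extension conjecture is false.*

**Theorem C.** *Let $g$ be non-round, and let $\epsilon>0$ be sufficiently small depending on $g$.*

1. *If $\lambda_1(g)>0$ and $0<H\le\epsilon$, then*
$$\frac r2-\frac{C(g)}{\log(1/\epsilon)}\le\mathfrak m_{\rm nh}(g,H)<\frac r2=\mathfrak m_{\rm out}(g,H).$$
2. *No extension with $H\le\epsilon$ is static vacuum with a potential that is positive in the interior and tends to $1$ at infinity.*

Part 2 is a by-product. The case $H=0$ is due to Miao [Mi1], and the statement may overlap with the counterexamples in [An].

The difficulty throughout is that an extension has no a priori bounds, even near $\Sigma$. Theorem 3 below overcomes this: a mean convex enclosing surface that touches an almost minimal boundary at one point must be close to it in measure. Its proof combines Stern's level-set formula [St] with Witten's spinor method. Theorem A then follows from a conformal deformation inspired by [Br] and a refinement of Herzlich's argument [He].

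From now on we scale so that $|\Sigma|_g=4\pi$.

## 2. Tools

**(T1) Least-area enclosures** [HI, §1]. Every extension has an outermost enclosing surface of least area. It is $C^{1,1}$, has nonnegative weak mean curvature, and is smooth and minimal away from $\Sigma$. It is connected, because discarding extra components and filling holes decreases area.

**(T2) Penrose inequality** [Br, HI]. An outer-minimizing minimal enclosing surface of area $a$ satisfies $m\ge\sqrt{a/16\pi}$. If equality holds, the exterior of the outermost minimal surface is a Schwarzschild exterior.

**(T3) Corner smoothing** [BMN, Theorem 5 and its proof]. Suppose two metrics are glued along isometric boundaries, and the inner one has strictly larger mean curvature. The inner metric can be changed in an arbitrarily thin layer so that the result is smooth. The change is arbitrarily small in $C^0$, with arbitrarily small loss in the common lower bound for $R$.

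**(T4) Stern's inequality** ([St]; see also the proof of [Mi2, Lemma 3.1]). Let $\Omega$ be compact and oriented, and let $H_N$ be its boundary mean curvature for the outward normal $N$. Let $k$ be harmonic, equal to $0$ and $1$ on the two boundary components. Then

$$\frac12\int_\Omega\Big(\frac{|\nabla^2k|^2}{|\nabla k|}+R|\nabla k|\Big)+\int_{\partial\Omega}H_N|\nabla k|\le2\pi\int_0^1\chi(\{k=s\})\,ds.$$

If $\Omega$ is diffeomorphic to a domain in $\mathbb R^3$, the maximum principle shows that regular level sets are connected. The right side is then at most $4\pi$.

**(T5) Lichnerowicz formula.** On a compact connected oriented $3$-manifold $W$,

$$\int_W\Big(|\nabla\psi|^2+\frac R4|\psi|^2-|D\psi|^2\Big)=\int_{\partial W}\Big(\langle\mathcal D\psi,\psi\rangle-\frac{H_N}2|\psi|^2\Big).$$

Here $\mathcal D$ is the intrinsic Dirac operator of $\partial W$. It anticommutes with Clifford multiplication by $N$. The projections $P_\pm=\frac12(1\pm iN\cdot)$ define mutually adjoint elliptic boundary conditions for $D$ [HMZ, BB].

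**Lemma 1.** *Let $\mu\ge0$, and let $\sigma=P_\pm\sigma$ be a smooth spinor on $\partial W$. There is a smooth $\psi$ with $D\psi=\mp i\mu\psi$ and $P_\pm\psi=\sigma$. In $L^2$ norms,*

$$\|P_\mp\psi\|_{\partial W}^2+2\mu\|\psi\|_W^2=\|\sigma\|^2,$$
$$\int_W\Big(|\nabla\psi|^2+\frac R4|\psi|^2\Big)+\frac12\int_{\partial W}H_N|\psi|^2\le\frac\mu2\|\sigma\|^2+2\|\mathcal D\sigma\|\,\|\sigma\|.$$

*Proof.* The identity is Green's formula for $D$. Together with unique continuation, it shows that the homogeneous problem and its adjoint have only the zero solution. This gives existence. The inequality follows from (T5), the identity, and $\int\langle\mathcal D\psi,\psi\rangle=2\operatorname{Re}\int\langle\mathcal D\sigma,P_\mp\psi\rangle$. ∎

Fix finitely many spinors $\sigma_a=P_+\sigma_a$ on $(\Sigma,g)$ with $\sum_a|\sigma_a|^2=1$.

## 3. Estimates on a slab

Fix a smooth function $0<v\le1$ on $\Sigma$. Constants $C$ depend on $g$ and $v$, and never on the extension.

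Consider an extension with $H\le\epsilon$ and a connected enclosing surface $T$. Attach to $M$ the inner collar

$$Z=\Sigma\times[-b,0],\qquad v^2dt^2+e^{2\epsilon t}g,$$

where $\epsilon$ and $b$ are small and positive. Its slices have mean curvature $2\epsilon/v>H$, and its scalar curvature is

$$R=2e^{-2\epsilon t}\,Lv/v-6\epsilon^2/v^2. \tag{2}$$

Let $\Omega$ be the region between $B=\Sigma\times\{-b\}$ and $T$. Let $k$ be harmonic on $\Omega$, with $k=1$ on $B$ and $k=0$ on $T$. Put

$$\rho=|\nabla k|,\qquad \nu=\nabla k/\rho,\qquad \Lambda=\int_\Omega\rho^2.$$

By the Dirichlet principle, $\Lambda$ is continuous in $b$ and $\Lambda\le C/b$.

Once $b$ has been chosen, we smooth the corner by (T3), in a layer of $Z$ as thin as we wish. This changes $\Lambda$ arbitrarily little and keeps $R\ge-C$ on $Z$. In the rest of this section the corner has been smoothed, and $T$ is smooth with $H_T\ge-1$.

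We have $\int_B\rho=\int_T\rho=\Lambda$ and $\int_Z\rho\le C\sqrt{b\Lambda}\le C$. Using (T4), we get

$$\frac12\int_\Omega\frac{|\nabla^2k|^2}\rho+\frac12\int_ZR\rho+\int_TH_T\rho\le4\pi+C\epsilon\Lambda,\qquad\int_ZR\rho\ge-C. \tag{3}$$

For Lipschitz $\Phi$, integrating $\operatorname{div}(\Phi k\nabla k)$ gives

$$\int_\Omega\Phi\rho^2=\int_B\Phi\rho-\int_\Omega k\langle\nabla\Phi,\nabla k\rangle. \tag{4}$$

The next lemma is a trace inequality that needs no control of the geometry of $\Omega$. We write $\nabla^\top$ for the gradient along the level sets of $k$.

**Lemma 2.** *Suppose $\Lambda\ge1$, and let $\tau,\alpha>0$ satisfy $\int_{\{\rho\ge\tau\}}|\nabla^2k|^2/\rho^2\le\alpha^2$. Let $Y$ be a smooth $1$-form on $B$ with $|Y|\le1$ and $\|Y\|_{H^1}\le1$. There is a locally Lipschitz function $\Theta$ on $\{\rho>0\}$ with*

$$0\le\Theta\le C,\qquad\Theta\le|Y|\text{ on }B,\qquad\|\nabla\Theta\|_{L^2(\{\rho\ge\tau\})}\le C(\alpha+\Lambda^{1/4}),$$

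*and with the following property. If $F:[0,\infty)\to[0,1]$ is Lipschitz, vanishes on $[0,\tau]$ and satisfies $|sF'(s)|\le2$, then*

$$\Big|\int_BF(\rho)\,dY\Big|\le\int_\Omega\Theta\,\rho\,|\nabla^\top F(\rho)|+C\alpha\Lambda^{1/4}. \tag{5}$$

*Proof.* Apply Lemma 1 on $\Omega$ with $\mu=0$ and zero data on $T$. We obtain harmonic spinors with $P_+\psi_a=\sigma_a$ and $P_-\psi_a'=Y\cdot\sigma_a$ on $B$. Let $\Psi$ be the tuple of all of them.

Integration in $t$ gives $\int_Z|\Psi|^2\le Cb\|\Psi\|_B^2+Cb^2\|\nabla\Psi\|_\Omega^2$. So the negative scalar curvature term in Lemma 1 can be absorbed, and

$$\|\Psi\|_{L^2(B)}+\|\nabla\Psi\|_{L^2(\Omega)}\le C.$$

Put $\Pi\psi=\psi/\max(1,|\psi|)$ and $P_\pm^\nu=\frac12(1\pm i\nu\cdot)$. On $\{\rho>0\}$ define the $1$-form

$$\theta(X)=\sum_a\operatorname{Re}\big\langle X\cdot\Pi P_+^\nu\psi_a,\ \Pi P_-^\nu\psi_a'\big\rangle.$$

On $B$ we have $\nu=N$, so $\theta=Y$ there. Also

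$$|\theta|\le C,\qquad|\nabla\theta|\le C\big(|\nabla\Psi|+|\Psi|\,|\nabla^2k|/\rho\big).$$

Set $\ell=\Lambda^{1/4}/\alpha$, $\chi=(1-|\Psi|/\ell)_+$ and $\Theta=\chi|\theta|$. Then $\|\nabla\chi\|_2\le C/\ell$. On $\{\rho\ge\tau,\ \chi>0\}$ we have $\|\nabla\theta\|_2\le C(1+\ell\alpha)$. The stated bounds on $\Theta$ follow.

Write $F=F(\rho)$. Since $1-\chi\le|\Psi|/\ell$, replacing $F$ by $\chi F$ on the left of (5) costs at most $C/\ell$. Since $k=0$ on $T$, Stokes' theorem gives

$$\int_B\chi F\,dY=\int_\Omega(\chi\,dF+F\,d\chi)\wedge(dk\wedge\theta+k\,d\theta).$$

The term $\chi\,dF\wedge dk\wedge\theta$ is bounded by the integrand in (5). As $\|\nabla F\|_2\le2\alpha$, the other terms contribute at most

$$C\sqrt\Lambda/\ell+C(\alpha+1/\ell)(1+\ell\alpha)\le C\alpha\Lambda^{1/4}.\qquad∎$$

## 4. A strong maximum principle under $R\ge0$

**Theorem 3.** *Let $g$ be any metric of area $4\pi$. There is $C=C(g)$ such that the following holds for all small $\epsilon$, with $\eta=C/\log(1/\epsilon)$. In an extension with $H\le\epsilon$, let $T$ be a connected $C^{1,1}$ enclosing surface with $H_T\ge0$ and $T\cap\Sigma\ne\emptyset$. Then every smooth $w:M\to[0,1]$ vanishing on $\Sigma$ satisfies*

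$$\int_T(1-w)\ge4\pi-\eta\,\big(1+\|\nabla w\|_{L^2(M)}\big).$$

*Proof.* **Step 1: choice of collar.** Take $v=1$. Near a contact point, $T$ is a graph over $\Sigma$ of height $O(|x|^2)$. Estimating the energy along vertical segments gives

$$\Lambda\ge a\int_{|x|<a}\frac{dx}{b+|x|^2},$$

where $a>0$ depends on the extension and on $T$, but not on $b$. So $\Lambda\to\infty$ as $b\to0$. We may therefore choose $b\le C\epsilon$ with $\Lambda=1/\epsilon$.

Smooth the corner. Mollify $T$ as a graph and push it slightly outward. Mean curvature is affine in second derivatives, with continuous coefficients, so the new surface can be taken arbitrarily $C^1$-close to $T$ with $H_T\ge-\epsilon$. It suffices to treat this surface. We may assume $\frac12\le\epsilon\Lambda\le2$. By (3),

$$\int_\Omega|\nabla^2k|^2/\rho\le C. \tag{6}$$

**Step 2: a dyadic inequality.** Define

$$A(\tau)=|B\cap\{\rho\ge\tau\}|,\qquad x_j=2^jA(2^j),\qquad J_j=2^j\int_{\{\rho\ge2^j\}}\frac{|\nabla^2k|^2}{\rho^2}.$$

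By (6), $\sum_{j\ge0}J_j\le C$. Fix $\tau=2^j\ge1$.

Apply (4) with $\Phi=\zeta(\rho)^2$, where $\zeta$ is a cutoff equal to $1$ on $[\tau,2\tau]$ and supported in $[\tau/2,4\tau]$. Cauchy–Schwarz and (6) give

$$\int_{\{\tau\le\rho\le2\tau\}}\rho^2\le2\int_B\zeta^2\rho+4\int_\Omega|\nabla\zeta(\rho)|^2\le C(x_{j-1}+1).$$

Take $F(s)=\min\{1,(s/\tau-1)_+\}$ in Lemma 2. We obtain

$$\Big|\int_BF(\rho)\,dY\Big|^2\le C2^{-j}J_j\big(x_{j-1}+\sqrt\Lambda\big)\big(\|Y\|_\infty+\|Y\|_{H^1}\big)^2.$$

By approximation this holds for all $Y\in C^0\cap H^1$.

Let $\omega=\min\{A(2\tau),|B|-A(\tau)\}$, and suppose $\omega>0$. Choose subsets $E_1\subset\{\rho\ge2\tau\}$ and $E_0\subset\{\rho<\tau\}$ of $B$, each of area $\omega$. Solve $\Delta_Bu=\omega^{-1/2}(1_{E_1}-1_{E_0})$ and put $Y=*du$.

Elliptic estimates give $\|Y\|_{H^1}\le C$. The gradient of the Green function of $B$ is at most $C/\mathrm{dist}$, so also $\|Y\|_\infty\le C$. Since $\int_BF(\rho)\,dY=\sqrt\omega$, we conclude that

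$$2^j\min\{A(2^{j+1}),\,|B|-A(2^j)\}\le CJ_j\big(x_{j-1}+\sqrt\Lambda\big). \tag{7}$$

**Step 3: $\rho$ is large on most of $B$.** Let $n$ be the least integer with $2^n\ge\sqrt\Lambda$ and $A(2^n)\le|B|/2$. For $j\ge n$, (7) gives

$$x_{j+1}\le CJ_j(x_{j-1}+2^n).$$

We have $x_{n-1},x_n\le C2^n$ and $\prod_j(1+CJ_j)\le C$. Induction gives $x_j\le C2^n$ for all $j\ge n-1$. Summing the recursion then gives $\sum_{j\ge n}x_j\le C2^n$. Therefore

$$\Lambda=\int_B\rho\le2^n|B|+2\sum_{j\ge n}x_j\le C2^n.$$

It follows that at least $\frac14\log_2\Lambda-C$ integers $j$ satisfy $\Lambda^{3/4}\le2^j\le2^{n-2}$. For these, $A(2^{j+1})>|B|/2$, so (7) gives $|B|-A(2^j)\le CJ_j$. Since $\sum J_j\le C$, there is $\tau\ge\Lambda^{3/4}$ with

$$A(\tau)\ge|B|-C/\log\Lambda.$$

**Step 4: an approximate calibration.** Let $X=-\zeta(\rho)\nu$, where now $\zeta$ increases linearly from $0$ at $\tau/2$ to $1$ at $\tau$, and is constant otherwise. The support of $X$ has volume at most $4\Lambda/\tau^2\le4\Lambda^{-1/2}$. On this support $|\operatorname{div}X|\le C|\nabla^2k|/\rho$. By (6),

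$$\|X\|_2+\|\operatorname{div}X\|_1\le C\Lambda^{-1/4}.$$

Extend $w$ by zero to $Z$ and integrate $\operatorname{div}((1-w)X)$. Since $|X|\le1$,

$$\int_T(1-w)\ge A(\tau)-C\Lambda^{-1/4}(1+\|\nabla w\|_2).$$

Finally $|B|=4\pi e^{-2\epsilon b}$, and the theorem follows. ∎

## 5. A gap between mass and capacity

Let $\phi$ be harmonic on $M$, with $\phi=0$ on $\Sigma$ and $\phi=1-\mathfrak c/|x|+o(|x|^{-1})$ at infinity. The capacity $\mathfrak c$ satisfies $4\pi\mathfrak c=\int_M|\nabla\phi|^2=\int_\Sigma|\nabla\phi|$. We use two known results.

- Every extension satisfies $4\pi+\int_\Sigma H|\nabla\phi|\ge3\int_\Sigma|\nabla\phi|^2$ [Mi2, Theorem 3.1].
- On a sphere of area $4\pi$, the least eigenvalue of $|\mathcal D|$ is at least $1$, with equality only for the round metric [Bä].

**Proposition 4.** *If $g$ is non-round, there are $c\in(0,\frac14]$ and $\epsilon>0$ such that every extension with $H\le\epsilon$ satisfies*

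$$\mathfrak c\le\tfrac12-c\qquad\text{or}\qquad m\ge\mathfrak c+2c.$$

*Proof.* The metric $\tilde\gamma=(\frac{1+\phi}2)^4\gamma$ has nonnegative scalar curvature and mass $m-\mathfrak c$. Its boundary metric is $g/16$, and its boundary mean curvature is $4(H+4|\nabla\phi|)$. Its harmonic potential is $\tilde\phi=2\phi/(1+\phi)$, with capacity $\mathfrak c/2$.

Cauchy–Schwarz and Miao's inequality for $\tilde\gamma$ give

$$4\pi\mathfrak c^2\le\int_\Sigma|\nabla\phi|^2\le\pi+\frac12\int_\Sigma H|\nabla\phi|\le\pi+2\pi\epsilon\mathfrak c.$$

So $\mathfrak c\le1$ if $\epsilon\le1$. Suppose $\mathfrak c>\frac12-c$. Then

$$\int_\Sigma\big(|\nabla\phi|-\tfrac12\big)^2\le2\pi\epsilon+4\pi c. \tag{8}$$

Consider spinors on $(M,\tilde\gamma)$ whose boundary values lie in the negative spectral subspace of $\mathcal D$. For these, the boundary term on $\Sigma$ in (T5) is $-Q(\psi)$, where

$$Q(\psi)=\frac14\int_\Sigma\Big(\langle|\mathcal D_g|\psi,\psi\rangle-\big(\tfrac H2+2|\nabla\phi|\big)|\psi|^2\Big)dA_g.$$

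Bär's theorem and the embedding $H^{1/2}(\Sigma)\subset L^4(\Sigma)$ give

$$\int_\Sigma\big(\langle|\mathcal D_g|\psi,\psi\rangle-|\psi|^2\big)\ge c_1\|\psi\|_{L^4}^2,\qquad c_1=c_1(g)>0.$$

By (8) and Hölder's inequality, $Q(\psi)\ge\frac{c_1}8\|\psi\|_{L^4}^2$ once $c$ and $\epsilon$ are small.

We now argue as in [He]; see [BC] for the analytic framework. Since $Q\ge0$, decaying spinors with this boundary condition satisfy $\|D\psi\|_2\ge\|\nabla\psi\|_2$. The condition is self-adjoint because $\ker\mathcal D=0$, so the same estimate excludes a cokernel. Hence there is a harmonic spinor with this boundary condition that is asymptotic to a constant unit spinor. Witten's identity gives

$$4\pi(m-\mathfrak c)\ge\|\nabla\psi\|_{L^2(\tilde\gamma)}^2+\tfrac{c_1}8\|\psi\|_{L^4(\Sigma)}^2.$$

Integrating $\operatorname{div}(|\psi|\nabla\tilde\phi)$ in the metric $\tilde\gamma$ gives

$$\frac\pi2\le2\pi\mathfrak c\le\frac12\int_\Sigma|\psi||\nabla\phi|\,dA_g+\sqrt{2\pi\mathfrak c}\,\|\nabla\psi\|_{L^2(\tilde\gamma)}\le C\sqrt{m-\mathfrak c}.$$

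The constant $C$ does not depend on $c$. Decreasing $c$ completes the proof. ∎

## 6. Lower bounds for the mass

Let $g$ be non-round, and let $c$ be as in Proposition 4. Take $\epsilon$ so small that this proposition holds and $5\eta\le c$ in Theorem 3. All these constants can be chosen locally uniformly in $g$.

Consider an extension with $H\le\epsilon$ and $m\le\frac12$. Proposition 4 forces $\mathfrak c\le\frac12-c$.

For $0\le s<1$ put $\gamma_s=(1-s\phi)^4\gamma$. After rescaling coordinates at infinity, this is an extension with boundary metric $g$ and mean curvature $H-4s|\nabla\phi|\le\epsilon$. Its mass is

$$m(s)=(1-s)^2m+2s(1-s)\mathfrak c\le\tfrac12-2cs-(1-s)^2\big(\tfrac12-m\big). \tag{9}$$

Let $T_s$ be its least-area enclosure from (T1), and let $a(s)\le4\pi$ be the $\gamma_s$-area of $T_s$. The function $a$ is continuous. Comparison with large coordinate spheres shows that $a(s)\to0$ as $s\to1$.

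We claim that

$$T_s\cap\Sigma\ne\emptyset\quad\Longrightarrow\quad a(s)\ge4\pi-\eta\ \text{ and }\ a(s)\ge a(0)-120\eta s. \tag{10}$$

The first bound is Theorem 3 for $\gamma_s$ with $w=0$. It implies the second when $s\ge\frac12$. For $s\le\frac12$, take $w=\phi$, whose $\gamma_s$-energy is at most $4\pi\mathfrak c\le2\pi$. Theorem 3 gives $\int_{T_s}\phi\,dA_s\le4\eta$, and so

$$a(0)\le\int_{T_s}(1-s\phi)^{-4}dA_s\le\int_{T_s}(1+30s\phi)\,dA_s\le a(s)+120\eta s.$$

This proves (10). In particular $T_s$ is disjoint from $\Sigma$ for $s$ near $1$. Let

$$s_*=\inf\{s:\ T_s\cap\Sigma=\emptyset\}<1.$$

When $T_s$ is disjoint from $\Sigma$ it is minimal, so (T2) applies. By continuity and (10),

$$m(s_*)\ge\sqrt{\frac{a(s_*)}{16\pi}}\ge\frac{a(s_*)}{8\pi}\ge\frac{a(0)}{8\pi}-5\eta s_*.$$

Together with (9), this gives

$$(1-s_*)^2\big(\tfrac12-m\big)+cs_*\le\frac{4\pi-a(0)}{8\pi}. \tag{11}$$

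**Proof of Theorem A.** Suppose $\Sigma$ is outer-minimizing and $m\le\frac12$. Then $a(0)=4\pi$, so (11) forces $m=\frac12$ and $s_*=0$. This proves the inequality.

In this equality case there are $s_i\to0$ for which $T_{s_i}$ is a stable minimal surface. These surfaces lie in a fixed compact set, and their areas tend to $4\pi$. By Schoen's curvature estimate for stable surfaces, a subsequence converges smoothly to a minimal enclosing surface. The multiplicity is one, because every enclosure has area at least $4\pi$.

The rigidity in (T2) now yields a round enclosing sphere of area $4\pi$. It differs from the non-round $\Sigma$, so $\Sigma$ is not strictly outer-minimizing.

The matching upper bound is the theorem of Chau and Han quoted above. Their extensions are strictly outer-minimizing, by the divergence theorem applied to the unit normal of the foliation. ∎

**Proof of the lower bound in Theorem C(1).** Suppose the interior contains no closed minimal surface. Then $T_0$ touches $\Sigma$, so $a(0)\ge4\pi-\eta$. If $m\le\frac12$, then (11) gives first $s_*\le\frac12$ and then

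$$m\ge\tfrac12-\eta.\qquad∎ \tag{12}$$

**Proof of Theorem C(2).** Let $V$ be a static potential as in the statement, so $\Delta V=0$ and $\nabla^2V=V\operatorname{Ric}$. It has the expansion $V=1-m/|x|+o(|x|^{-1})$. The maximum principle gives $V\ge\phi$, hence $m\le\mathfrak c$, as noted in [Mi2]. Proposition 4 then gives $m\le\frac12-c$.

Suppose $T_0$ were disjoint from $\Sigma$. Following Galloway [Ga], move it outward with speed $V$. The static equations give $\partial_t(H/V)=-|\mathrm{II}|^2$, so the area does not increase. This contradicts the choice of $T_0$ as outermost. Thus $T_0$ touches $\Sigma$, and (12) holds. This is impossible, since $\eta<c$. ∎

## 7. A negative eigenvalue forces a horizon

**Proposition 5.** *If $\lambda_1=\lambda_1(g)<0$, there is $\epsilon_0>0$ such that every extension with $H\le\epsilon_0$ has an enclosing surface of area less than $4\pi-\epsilon_0$.*

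This implies the first part of Theorem B. Choose $\epsilon\le\epsilon_0$ with $\eta<\epsilon_0$. By Theorem 3 the least-area enclosure cannot touch $\Sigma$, so it is minimal.

*Proof.* Suppose not. Then, along a sequence $\delta\to0$, there are extensions with $H\le\epsilon:=\delta^2$ in which every enclosure has area at least $4\pi-\delta^2$.

Choose $0<v\le1$ so that $1/v$ is a first eigenfunction of $L$, and put $I=\int_\Sigma1/v$. Fix a small $\kappa>0$, which is specified in Step 5.

**Step 1: a nearby, almost mean convex surface.** Let $W$ be the region between $\Sigma$ and a large, strictly mean convex coordinate sphere $S$. Apply Lemma 1 with $\mu=1/\delta$, data $\sigma_a$ on $\Sigma$ and zero data on $S$. The resulting tuple satisfies

$$|\Psi|\ge1\text{ on }\Sigma,\qquad\|\Psi\|_W^2\le C\delta,\qquad\|\nabla\Psi\|_W^2\le C/\delta.$$

Compose $|\Psi|$ with a smooth cutoff that equals $0$ on $[0,\frac12]$ and $1$ on $[1,\infty)$. Then cut off near $S$, using a function with gradient at most $1$. We obtain a smooth $h_0:W\to[0,1]$, vanishing near $S$, with

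$$h_0=1\text{ on }\Sigma,\qquad\int h_0\le C\delta,\qquad\int|\nabla h_0|^2\le C/\delta.$$

Put $h=\delta h_0-\delta^{3/2}$. Minimize $|\partial E|-\int_{E\cap M}h$ over sets $\mathbb B\subset E\subset\mathbb B\cup W$. Both boundary components are strict barriers, since $h>H$ on $\Sigma$ and $h<H_S$ on $S$. By the standard theory of $\mu$-bubbles [Gr], a minimizer exists, and its boundary is smooth, lies in the interior of $W$ and has mean curvature $h$.

Comparison with $\mathbb B$ gives

$$|\partial E|+\delta^{3/2}\operatorname{Vol}(E\cap M)\le4\pi+C\delta^2.$$

Let $E'$ be the component of $E$ containing $\mathbb B$, and let $T$ be its outer boundary component. Since $|T|\ge4\pi-\delta^2$,

$$\operatorname{Vol}(E\cap M)\le C\delta^{1/2},\qquad|\partial E\setminus T|\le C\delta^2.$$

**Step 2: choice of collar.** Form the slab of §3 with this $T$ and $v$. For $0<s<1$, the set $\mathbb B\cup(E'\cap M\cap\{k>s\})$ has perimeter at least $4\pi-\delta^2$. Hence

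$$|\Sigma\cap\{k>s\}|\le|E'\cap M\cap\{k=s\}|+C\delta^2.$$

The coarea formula gives $\int_\Sigma k\le C\delta^{1/4}\sqrt\Lambda+C\delta^2$.

For $b=\delta^{1/4}$ the right side tends to zero. Estimating the energy along vertical segments of $Z$ then gives

$$b\Lambda\ge(1-o(1))\int_\Sigma(1-k)^2/v=I-o(1).$$

On the other hand, for fixed $\delta$ we have $b\Lambda\to0$ as $b\to0$, because $T\cap\Sigma=\emptyset$. So we can choose $b\le\delta^{1/4}$, and smooth the corner in a layer of width $o(b)$, in such a way that

$$b\Lambda\to(1-\kappa)I.$$

Extend $h_0$ by $1$ to $Z$. Then

$$\int_Th_0\rho=\Lambda-\int_\Omega\langle\nabla h_0,\nabla k\rangle\ge\Lambda-C\sqrt{\Lambda/\delta}.$$

Inserting this in (3) gives $(1-o(1))\delta\Lambda-C\sqrt{\delta\Lambda}\le C$, so $\delta\Lambda\le C$. Using (3) again, now with $H_T\ge-\delta^{3/2}$, we get

$$\frac12\int_\Omega\frac{|\nabla^2k|^2}\rho+\frac12\int_ZR\rho\le4\pi+o(1). \tag{13}$$

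In particular (6) holds.

**Step 3: a limit on $\Sigma$.** Put $t=bs$, and regard $q=\sqrt{b\rho}$ as a function on $\Sigma\times[-1,0]$. By (6),

$$\iint\big(|\nabla_gq|^2+b^{-2}|\partial_sq|^2\big)\,dA_g\,ds\le C,\qquad\int_Bq^2\le C.$$

A subsequence converges weakly in $H^1$ to a function independent of $s$. The convergence is strong in $L^2$, and so is the convergence of the traces on $B$. Write the limit as $\sqrt{f/v}$. Then

$$\int_\Sigma(1-f)/v=\kappa I. \tag{14}$$

The function $e^{-2\epsilon t}$ is harmonic on the unmodified collar. Take the affine function of it that equals $1$ on $B$ and $0$ where the smoothing layer begins. It is a lower barrier for $k$, so $b\rho\le(1+o(1))/v$ on $B$. Thus $0\le f\le1$.

Since $|\nabla^\top\rho|^2\le\frac12|\nabla^2k|^2$, (2) and (13) give

$$\limsup\int_\Omega\frac{|\nabla^\top\rho|^2}\rho\le\mathcal E:=4\pi-\int_\Sigma f\,\frac{Lv}v. \tag{15}$$

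**Step 4: passing the energy to the limit.** Fix $a\in(0,1)$ and a form $Y$ as in Lemma 2. Constants in this step may depend on $a$. Let

$$G(s)=\log\big(a^{-1}\min\{\max\{s,a\},a^{-1}\}\big).$$

Apply Lemma 2 with $\tau=a/(2b)$ and $\alpha=C\sqrt b$, taking for $F(\rho)$ a constant multiple of $G(b\rho)$. Let $\zeta$ be a cutoff equal to $1$ on $[a,1/a]$ and supported in $[a/2,2/a]$. Since $\Lambda$ is comparable to $1/b$,

$$\Big|\int_BG(b\rho)\,dY\Big|\le\Big(\int_\Omega\frac{|\nabla^\top\rho|^2}\rho\Big)^{1/2}\Big(\int_\Omega\zeta(b\rho)\Theta^2\rho\Big)^{1/2}+O(b^{1/4}).$$

The function $\Phi=\zeta(b\rho)\Theta^2/\rho$ satisfies $\|\nabla\Phi\|_2\le Cb(\alpha+\Lambda^{1/4})=O(b^{3/4})$. So (4) gives

$$\int_\Omega\zeta(b\rho)\Theta^2\rho\le\int_B|Y|^2+O(b^{1/4}).$$

In the limit, (15) yields $|\int_\Sigma G(f/v)\,dY|\le\sqrt{\mathcal E}\,\|Y\|_2$. By homogeneity this holds for all smooth $Y$. Hence $\int|\nabla G(f/v)|^2\le\mathcal E$.

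Now let $a\to0$. Since $f\not\equiv0$, the Poincaré inequality shows that $y=-\log f\ge0$ belongs to $H^1(\Sigma)$, and

$$\int_\Sigma|\nabla y+\nabla\log v|^2\le4\pi-\int_\Sigma e^{-y}\,\frac{Lv}v. \tag{16}$$

**Step 5: contradiction.** Gauss–Bonnet gives $4\pi=\int(Lv/v+|\nabla\log v|^2)$. Since $1/v$ is an eigenfunction, $Lv/v=\lambda_1-2\Delta\log v$. So (16) becomes

$$\int|\nabla y|^2+|\lambda_1|\int(1-e^{-y})\le2\int(y-1+e^{-y})\,\Delta\log v\le C_0\int y^2,$$

where $C_0=\|\Delta\log v\|_\infty$. Choose $y_0>0$, depending only on $g$, such that

$$C_0y^2\le\tfrac12|\lambda_1|(1-e^{-y})+4C_0(y-y_0)_+^2\qquad\text{for all }y\ge0.$$

By (14), $|\{y>y_0\}|\le C\kappa$. For small $\kappa$, the Sobolev inequality on $\Sigma$ gives

$$\int(y-y_0)_+^2\le C\Big(\int_{\{y>y_0\}}|\nabla y|\Big)^2\le C\kappa\int|\nabla y|^2.$$

These constants do not depend on $\kappa$. If $\kappa$ was chosen small enough, the last three displays force $y=0$. This contradicts (14). ∎

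## 8. Two constructions

In this section constants may depend on the metric being deformed. Both constructions use the following boundary layer.

Suppose $R>0$ near a compact boundary. Let $z$ be the distance to the boundary, and let $q>0$ be a smooth function on it. Fix a cutoff $\chi(z)$ that equals $1$ near $0$ and has small support. For small $\xi>0$ put

$$w=1+\tfrac14\,q\,\chi(z)\,\xi\,(1-e^{-z/\xi}).$$

Then

$$w=1+O(\xi),\qquad4\nabla w=q\chi e^{-z/\xi}\nabla z+O(\xi), \tag{17}$$

and $\Delta w\le\frac14q\chi e^{-z/\xi}(C-1/\xi)+C\xi\le C\xi$. So multiplying the metric by $w^4$ keeps $R>0$ in the layer. It preserves the boundary metric, and it adds $q$ to the boundary mean curvature with respect to $\nabla z$.

### The ball in Theorem B

The form $\int(|\nabla\varphi|^2+K\varphi^2)$ is scale invariant, and it is negative for a logarithmic cutoff on the catenoid. Thin necks of Delaunay unduloids converge to the catenoid after rescaling. Cut such an unduloid at two consecutive bulges and close it with convex caps. This gives a strictly mean convex sphere in $\mathbb R^3$ with $\lambda_1<0$.

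Both properties persist in the spherical metric $(1+\delta|x|^2)^{-2}|dx|^2$ for small $\delta>0$, and the enclosed ball then lies in an open hemisphere. Let $(g,H_0)$ be its boundary data.

Choose a constant $H$ with $0<H<\min\{\epsilon(g),\min H_0\}$. Apply the boundary layer to the ball, with $q=H_0-H$. The new ball has $R>0$ and boundary data $(g,H)$.

By (17), the surfaces $\{z=\text{const}\}$ in the layer have outward mean curvature at least $H-O(z+\xi)>0$. The maximum principle keeps closed minimal surfaces out of the layer, and an open hemisphere contains none. This completes the proof of Theorem B. ∎

### The strict inequality in Theorem C(1)

Let $u>0$ be a first eigenfunction of $L_g$. Choose a nonconstant smooth function $0\le p<\frac12$ that is small in $C^3$, and put $g'=g-u^2dp^2$. Then $L_{g'}u>0$, and $g'$ has area radius $r'<r$. In the metric $u^2dt^2+g'$, the graph $\{t=p\}$ has induced metric $g$ and mean curvature less than $H$.

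By [MS, Lemma 1.2], there is a path $g_t$ from $g'$ to a round metric, with fixed area form and $\lambda_1(g_t)>0$. Take it constant near both ends. Choose $u_t>0$ with $L_{g_t}u_t>0$, equal to $u$ near the start and constant near the end. This is possible because the condition on $u_t$ is convex.

Traverse the path slowly on a long interval $[0,t_1]$, keeping it constant on $[0,1]$. The metric $u_t^2dt^2+g_t$ then has

$$R=\frac{2L_{g_t}u_t}{u_t}-\frac{|\partial_tg_t|^2}{4u_t^2}>0.$$

Choose $\beta(x,t)$ with $\partial_t\beta>0$, equal to $t-p$ for $t\le\frac12$ and to $t$ for $t\ge1$. For small $s>0$, the metric $u_t^2dt^2+e^{s\beta}g_t$ has $R>0$ and strictly mean convex slices. The graph still has metric $g$, and its mean curvature $H_1$ is still less than $H$.

Near $t_1$ this metric is rotationally symmetric. The Hawking mass of the last slice tends to $r'/2$ as $s\to0$. By [CCMM, Proposition 2.1], such a collar continues to a Schwarzschild end of any larger mass, with $R\ge0$ and strictly mean convex slices. Choose this mass less than $r/2$.

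Remove $\{t<p\}$, and apply the boundary layer with $q=H-H_1$. The result is an extension of $(g,H)$. Near the graph $\langle\nabla z,\nabla t\rangle>0$, so by (17) the level sets of $t$ remain strictly mean convex. A closed minimal surface would violate the maximum principle at its largest value of $t$. Hence $\mathfrak m_{\rm nh}(g,H)<r/2$. ∎
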